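\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}

\newcommand{\A}{\mathbb{A}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\SO}{\mathrm{SO}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Meas}{Meas}
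\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Nm}{N}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\inv}{inv}

\numberwithin{equation}{subsection}
\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}

\title[$p$-adic J-L over CM fields]{A $p$-adic Jacquet-Langlands correspondence over CM fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $D$ be a quaternion algebra over a CM field, split above $p$. We show that the eigenvarieties of $D^\times$ modulo its center and of $\PGL_2$ agree near every non-critical classical cuspidal point that is special where $D$ ramifies. They therefore share all irreducible components through such a point, although classical points need not be dense in these components. In particular, Galois representations can be attached to the non-classical quaternionic eigenforms on them. The proof is geometric: from the higher cohomology of an indefinite line bundle on an ordinary CM abelian variety we construct, over any totally complex field, Hecke-equivariant maps between the completed cohomologies of the two groups.
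\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $p$ be a prime, $F$ a totally complex number field of degree $2d$, and $D/F$ a quaternion division algebra split at the places above $p$. Put $G=\PGL_2$ and $G'=D^\times/F^\times$. A choice of levels gives locally symmetric spaces $Y$ for $G$ and $M$ for $G'$, both of dimension $3d$. When $d=1$, $Y$ is a Bianchi orbifold and $M$ is a closed arithmetic hyperbolic $3$-orbifold.

The classical Jacquet-Langlands correspondence compares the Hecke eigensystems in the complex cohomology of $Y$ and $M$. Over $\Q$ it has mod $p$ and $p$-adic refinements. Serre \cite{Serre} compared mod $p$ eigensystems by restricting modular forms to the supersingular locus, and S.~Howe \cite{SHowe} lifted that argument to an isomorphism of completed Hecke algebras. Chenevier \cite{Che} compared the eigencurves; see \cite{New,Bir} for totally real fields. These arguments all use the geometry of a Shimura variety or the density of classical forms.

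Over $F$ neither is available. The spaces $Y$ and $M$ are not Shimura varieties, and there are Hida families over imaginary quadratic fields with only finitely many classical members \cite{CM,Serban}. The classical correspondence says nothing about the other members of such a family. Calegari and Venkatesh \cite{CV} conjecture that the correspondence nevertheless extends to torsion classes, and their main theorems compare the orders of homology groups by means of analytic torsion.

In this paper we construct Hecke-equivariant maps from the $p$-adic cohomology of $M$ to that of $Y$, and we use them to transfer entire $p$-adic families.

\subsection{A $p$-adic Jacquet-Langlands correspondence}
Fix tame levels $K^p$ and $K'^p$, and take Iwahori level at $p$. Let $\T$ be the polynomial ring on the operators $U_\fp$ for $\fp\mid p$ and $T_v$ for $v$ outside a finite set containing all the bad places. Overconvergent cohomology gives eigenvarieties $\cE_Y$ and $\cE_M$ over a common weight space, carrying coherent sheaves $\cM^i_Y$ and $\cM^i_M$ (see \S\ref{ss.eigen}).

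Let $\pi$ be a cohomological cuspidal representation of $G$ that has a Jacquet-Langlands transfer $\pi'$ to $G'$. Suppose that $\pi_p$ has Iwahori-fixed vectors and that
\[ m=\dim(\pi^p)^{K^p}\quad\text{and}\quad m'=\dim(\pi'^p)^{K'^p} \]
are non-zero. A choice of $U_\fp$-eigenvalues determines an eigensystem $x$. We call $x$ \emph{non-critical} if overconvergent and classical cohomology agree at $x$ for both $Y$ and $M$. This holds if $x$ has small slope, for example if it is ordinary \cite{BW}.

\begin{maintheorem}\label{thm.A}
Suppose $F$ is a CM field and $\pi_v$ is a twist of the Steinberg representation at each place where $D$ ramifies. If $x$ is non-critical, then the identity of $\T$ extends to an isomorphism
\[ \cO_{\cE_M,x}=\cO_{\cE_Y,x} \]
over weight space, and for every $i$ there is a Hecke-equivariant isomorphism of completed stalks
\[ (\widehat{\cM}^i_{M,x})^{\oplus m}\cong(\widehat{\cM}^i_{Y,x})^{\oplus m'}. \]
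Consequently $\cE_M$ and $\cE_Y$ have the same irreducible components through $x$.
\end{maintheorem}

There is no hypothesis on $p$ or on a residual representation. The components in question have dimension at least $d$, by Newton's appendix to \cite{Han} (see also \cite{BW}). To our knowledge, this is the first Jacquet-Langlands transfer for families in which classical points need not be dense.

\subsubsection{Galois representations}
Scholze's construction \cite{Sch} realizes $Y$ in the boundary of a unitary Shimura variety. The same procedure for $M$ would require an involution of the second kind on $D$, and a general $D$ has none. Theorem \ref{thm.A} lets us avoid this.

\begin{maincorollary}\label{cor.B}
In the setting of Theorem \ref{thm.A}, let $z$ be any $\overline{\Q}_p$-point of an irreducible component of $\cE_M$ through $x$. There is a continuous semisimple representation $\mathrm{Gal}(\overline F/F)\to\GL_2(\overline{\Q}_p)$ that, for almost all $v$, is unramified at $v$ with Frobenius trace $z(T_v)$.
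\end{maincorollary}

\subsection{A correspondence on completed cohomology}\label{ss.introC}
We now allow any totally complex $F$, with ad\`ele ring $\A$, and fix an isomorphism $\iota:\CC\cong\CC_p$.

\begin{definition}
A \emph{CM datum of weight $k$} consists of:
\begin{enumerate}
\item a CM field $\cK$ with maximal totally real subfield $\cK^+\subset F$, such that $E=F\otimes_{\cK^+}\cK$ is a field, together with an $F$-embedding $E\subset D$;
\item a CM type $\Phi$ of $\cK$;
\item a character $\chi$ of $T(F)\backslash T(\A)$, where $T=E^\times/F^\times$, such that $\chi_\infty=\tau^k$.
\end{enumerate}
Here $\tau(t)=\prod_{\sigma\in\Phi_E}\sigma(t/\bar t)$, where $\Phi_E$ is the set of embeddings of $E$ extending an element of $\Phi$ and $\bar t$ is the conjugate of $t$ over $F$. The datum is \emph{ordinary} if $\iota\Phi$ and $\iota\overline\Phi$ induce disjoint sets of $p$-adic places of $\cK$. It \emph{detects} $\pi'$ if the period $f\mapsto\int_{T(F)\backslash T(\A)}f\chi$ is non-zero on $\pi'$.
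\end{definition}

Let $I\subset G_p:=\PGL_2(F\otimes\Q_p)$ be a compact open subgroup, which we use as the level at $p$ for both spaces. Let $V$ be the algebraic coefficient system of $\pi$.

\begin{maintheorem}\label{thm.C}
Suppose $\pi'$ is detected by an ordinary CM datum whose weight is sufficiently large in terms of $V$. Then for every linear map $j:(\pi'^p)^{K'^p}\to(\pi^p)^{K^p}$ there are morphisms
\[ J:R\Gamma(M,\cD)\longrightarrow R\Gamma(Y,\cD), \]
natural in the $\CC_p$-Banach representation $\cD$ of $I$, with the following properties.
\begin{enumerate}
\item They commute with the $T_v$, and with the $U_\fp$ when these are defined.
\item For $\cD=C(I,\CC_p)$ they give a $G_p$-equivariant map of completed cohomology.
\item For $\cD=V$ they act on the $\pi'$-part of $H^*(M,V)$ by $j$ away from $p\infty$ and by the identity at $p\infty$.
\end{enumerate}
\end{maintheorem}

Theorem \ref{thm.C} implies the conclusion of Theorem \ref{thm.A} over any totally complex field, provided a suitable datum exists. Over a CM field we prove that one does.

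\subsection{The method, and earlier work}
Shimizu \cite{Shi} realized the classical correspondence by a theta series on $G\times G'\times G'$. We restrict the last variable to $T$. The symplectic space $D^2$ then becomes the homology of a CM abelian variety of dimension $8d$, with a line bundle whose cohomology is concentrated in degree $4d$. Restriction to the origin gives an integral class of degree $4d$ in group cohomology. The abelian variety is ordinary, so this class takes values in $p$-adic measures. Integrating it over $T$ leaves a class of degree $3d$ on $Y\times M$, and $J$ is convolution with this class. A map of perfect complexes is an isomorphism near a point as soon as it is one at that point, so a single classical point suffices.

Several ideas are borrowed. Cohomological theta forms go back to Kudla and Millson \cite{KM}. The idea of constructing them integrally from the higher cohomology of a non-ample line bundle is due to Kallal and Venkatesh; we know their work only from an announcement and use no result from it. Equivariant coherent classes on CM abelian schemes, and their conversion into measures on the formal group, appear in the work of Kings and Sprang \cite{KS}, following Bannai and Kobayashi \cite{BK}. The differential form in \S\ref{ss.complex} is of the kind used by Bergeron, Charollois and Garc\'ia \cite{BCG}. The argument with Fourier coefficients in \S\ref{ss.nv} is modeled on one of R.~Howe \cite{Howe81}.

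\subsection{What remains open}
We do not prove the conjecture of Calegari and Venkatesh, or the equality of the full completed Hecke algebras. The maps $J$ are defined on all of completed cohomology, but we can only show that they are invertible near classical points. Components containing no classical point are not reached.

\subsection{Outline}
In \S\ref{s.prelim} we collect what we need about kernels, eigenvarieties and the Weil representation. In \S\ref{s.theta} we construct the theta class and compute its moments. In \S\ref{s.corr} we prove Theorem \ref{thm.C}. In \S\ref{s.nv} we produce CM data and deduce Theorem \ref{thm.A} and Corollary \ref{cor.B}. The endoscopic classification is used only in \S\ref{s.nv}.

\section{Preliminaries}\label{s.prelim}

\subsection{Notation}
We write $\A_f$ and $\A_f^p$ for the finite and the finite prime-to-$p$ ad\`eles of $F$. We put $F_p=F\otimes\Q_p$, with norm $\Nm:F_p^\times\to\Q_p^\times$ and module $|\cdot|$. Complex vector spaces are viewed as $\CC_p$-vector spaces through $\iota$. We identify $D_v$ with $M_2(F_v)$ whenever $D_v$ is split. With $\HH$ denoting hyperbolic $3$-space,
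\[ Y=G(F)\backslash\HH^d\times G(\A_f)/K^pI,\qquad M=G'(F)\backslash\HH^d\times G'(\A_f)/K'^pI. \]
For a locally profinite set $Z$, $\Meas(Z)$ is the space of linear forms on $C_c(Z,\CC_p)$ that are bounded on the functions supported in each compact set.

\subsection{Kernels}\label{ss.kernels}
Let $\cD$ be a Banach space with a continuous action of $I$. Let $\Ind\cD$ be the space of functions $f:G(\A_f)/K^p\to\cD$ with $f(gi)=i^{-1}f(g)$ for $i\in I$. Let $\ind'\cD$ be the analogous space of compactly supported functions for $G'$. By Shapiro's lemma and Poincar\'e duality on the compact space $M$,
\[ R\Gamma(Y,\cD)=C^\bullet(G(F),\Ind\cD),\qquad R\Gamma(M,\cD)=C_\bullet(G'(F),\ind'\cD)[-3d]. \]
Put
\[ Z=G(\A_f^p)/K^p\times G'(\A_f^p)/K'^p\times G_p, \]
with $(\gamma,\gamma')\in G(F)\times G'(F)$ acting on the last factor by $y\mapsto\gamma y\gamma'^{-1}$. A measure $\mu$ on $Z$ defines a map $\ind'\cD\to\Ind\cD$ by
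\[ (\mu*f)(g)=\sum_{h^p}\int_{G_p}f(h^p,y^{-1}g_p)\,d\mu(g^p,h^p,y), \]
and this is equivariant for $G(F)\times G'(F)$. So slant product with a class
\begin{equation}\label{eq.kernel} \Xi\in H^{3d}(G(F)\times G'(F),\Meas(Z)) \end{equation}
gives a morphism $J_\Xi:R\Gamma(M,\cD)\to R\Gamma(Y,\cD)$. It is natural in $\cD$, and it is linear over any Banach algebra over which $\cD$ is a module.

Left convolution commutes with right translation by $G_p$ and with continuous endomorphisms of $\cD$. Since $U_\fp$ has the form $f\mapsto\sum_ia_if(\,\cdot\,a_i)$, it commutes with $J_\Xi$. For $\cD=C(I,\CC_p)$ we have $\Ind\cD=C(G(\A_f)/K^p,\CC_p)$, whose cohomology is completed cohomology, and $J_\Xi$ is $G_p$-equivariant for the same reason. Finally, $T_v$ is its own transpose on $\PGL_2$, so $J_\Xi$ commutes with $T_v$ provided
\begin{equation}\label{eq.hecke} (T_v\otimes1)\Xi=(1\otimes T_v)\Xi. \end{equation}

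\subsection{Eigenvarieties}\label{ss.eigen}
In this subsection $I$ is the Iwahori subgroup. We recall the construction of \cite{Han,JN,BW}, with scalars extended to $\CC_p$. For an affinoid $\mathrm{Sp}\,R$ in weight space there is a flat Banach $R$-module of distributions $\cD_R$. Its fiber $\cD_\lambda$ at the weight $\lambda$ of $V$ surjects onto $V$. Given $h$, we may shrink $\mathrm{Sp}\,R$ around $\lambda$ so that $R\Gamma(Y,\cD_R)$ has a slope $\le h$ summand. This summand is a perfect complex, and its formation commutes with passage to the fiber. Its cohomology groups glue to the sheaves $\cM_Y^i$, and the images of $\T\otimes R$ in the endomorphisms of their sum glue to $\cE_Y$. The same applies to $M$.

Applying the construction to $Y\sqcup M$ gives a space $\cE$ in which $\cE_Y$ and $\cE_M$ are the closed subspaces cut out by the annihilators of $\cM^*_Y$ and $\cM^*_M$. The equalities in Theorem \ref{thm.A} are to be understood inside $\cE$.

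\begin{lemma}\label{lem.nakayama}
Let $x$ be non-critical. Let $J:R\Gamma(M,\cD)^{\oplus m}\to R\Gamma(Y,\cD)^{\oplus m'}$ be given by a matrix of kernels satisfying \eqref{eq.hecke}. If for $\cD=V$ it is an isomorphism on generalized $x$-eigenspaces, then the conclusions of Theorem \ref{thm.A} hold.
\end{lemma}
\begin{proof}
Take $h$ at least the slope of $x$. Let $C_M$ and $C_Y$ be the slope $\le h$ summands, tensored with the completion $\widehat R$ of $R$ at $\lambda$. Choose $t\in\T\otimes\CC_p$ separating $x$ from the finitely many other eigensystems of weight $\lambda$ and slope $\le h$. In the derived endomorphism ring of either complex, $t$ generates a finite $\widehat R$-algebra, which is a product of local rings. We obtain perfect summands $C_{M,x}$ and $C_{Y,x}$ whose cohomology groups are the completed stalks at $x$.

Composing $J$ with the inclusion and the projection gives $C_{M,x}^{\oplus m}\to C_{Y,x}^{\oplus m'}$. On cohomology, both over $\widehat R$ and in the fiber, this is the map induced by $J$, since $J$ commutes with $\T$. By naturality and non-criticality it is an isomorphism in the fiber. Its cone is perfect, and so vanishes by Nakayama's lemma. This gives the isomorphism of completed stalks.

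The ideals of $\cE_M$ and $\cE_Y$ thus agree in $\widehat\cO_{\cE,x}$, and hence in a neighborhood of $x$. Each irreducible component of $\cE$ through $x$ has a non-empty open subset inside both closed subspaces, so it lies in both. These are then exactly the components of either subspace through $x$.
\end{proof}

\subsection{The Weil representation}\label{ss.weil}
Fix a CM datum and put $\bG=G\times G'\times T$. Let $W=D^2$, viewed as row vectors, with the alternating form
\[ \langle x,y\rangle=\mathrm{Tr}_{F/\Q}\,\mathrm{Trd}(x_1\bar y_2-x_2\bar y_1). \]
An element $(g,h,t)\in\GL_2\times D^\times\times E^\times$ acts on $W$ by $x\mapsto hxt^{-1}g^{-1}$. It scales the underlying $F$-bilinear form by $\nu=\Nrd(h)/(t\bar t\det g)$.

Let $\Gamma^1\subset\mathrm{Sp}(W)$ be the image of the rational elements with $\nu=1$. Then $\Gamma^+=\Gamma^1/\{\pm1\}$ is the kernel of the surjection $\nu:\Gamma=\bG(F)\to F^\times/F^{\times2}$.

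Let $\omega=\omega_f\otimes\omega_\infty=\cS(D_\A)$ be the Schr\"odinger representation of the adelic Heisenberg group of $W$, and put $\theta_1(\phi)=\sum_{x\in D}\phi(x)$. The Weil representation gives an action of $\Gamma^1$ on $\omega$ that is compatible with the Heisenberg action and preserves $\theta_1$. By Schur's lemma these two properties characterize it.

We use Waldspurger's extension to similitudes (\cite{Wal}, \cite[\S2.1]{YZZ}), with trivial central character. Let $\Omega_v$ be the space of functions $\phi(x,u)$ on $D_v\times F_v^\times$ that are Schwartz in $x$ and satisfy $\phi(zx,z^{-2}u)=\phi(x,u)$ for $z\in F_v^\times$. The restricted tensor product $\Omega$ carries an action $\rho$ of $\bG(\A)$, and the map $\phi\mapsto\phi(\cdot,1)\in\omega$ is $\Gamma^1$-equivariant. The series
\[ \theta(\phi)(g)=\sum_{u\in F^\times/F^{\times2}}\sum_{x\in D}\rho(g)\phi(x,u)=\sum_{\gamma\in\Gamma^+\backslash\Gamma}\theta_1\big((\rho(\gamma g)\phi)(\cdot,1)\big) \]
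is automorphic on $\bG$.

Suppose $E_v$ is split. Choose a primitive idempotent $e\in E_v$ and write $t=t_1e+t_2(1-e)$. A partial Fourier transform realizes $\Omega_v$ on $X_v\times F_v^\times$, where $X_v=W_ve\cong M_2(F_v)$, with
\begin{equation}\label{eq.linear} \rho(g,h,t)\phi(x,u)=|t_1/t_2|_v\,\phi(t_1h^{-1}xg,\nu u). \end{equation}
In the resulting model $\omega_v=\cS(X_v)$, the subspace $X_v$ acts by translations and $W_v(1-e)$ acts by multiplication by characters. If only $D_v$ is split, we take $e\in D_v$, and \eqref{eq.linear} still holds for $t=1$.

On the dense open set where $x$ is invertible, $\phi$ is a function of
\[ y=x^{-1}\in\PGL_2(F_v)\quad\text{and}\quad s=u\det x\in F_v^\times, \]
and the substitution in \eqref{eq.linear} becomes $(y,s)\mapsto(g^{-1}yh,\ st_1/t_2)$.

\begin{lemma}\label{lem.hecke}
If $v$ is finite, $D_v$ is split, and $\phi\in\Omega_v$ is fixed by $\PGL_2(\cO_v)^2$, then $(T_v\otimes1)\phi=(1\otimes T_v)\phi$.
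\end{lemma}
\begin{proof}
For fixed $s$, $\phi$ is a bi-invariant function of $y$. Its left and right convolutions with $T_v$ agree, because the spherical Hecke algebra is commutative.
\end{proof}

For $\phi\in\Omega$, $f\in\pi$ and $f'\in\pi'$, put
\[ B(\phi,f,f')=\int_{\bG(F)\backslash\bG(\A)}\theta(\phi)(g,h,t)f(g)f'(h)\chi(t). \]
At a place split in $E$, identify $\pi_v'$ with $\pi_v$, fix an invariant bilinear form on it, and put
\begin{equation}\label{eq.Bv} B_v(\phi,f,f')=\int_{G(F_v)\backslash\bG(F_v)}(\rho(g,h,t)\phi)(1,1)\,\langle gf,hf'\rangle\,\chi_v(t), \end{equation}
with $G(F_v)$ embedded diagonally in the first two factors. By \eqref{eq.linear} this is a Godement-Jacquet integral at the central point. It converges absolutely because $\pi_v$ is unitary and generic, and it is not identically zero.

\begin{lemma}\label{lem.factor}
If the datum is ordinary and detects $\pi'$, then $B=B^p\otimes\bigotimes_{v\mid p\infty}B_v$. Every bilinear form on $(\pi^p)^{K^p}\times(\pi'^p)^{K'^p}$ equals $B^p(\phi^p,\cdot,\cdot)$ for some $\phi^p\in\Omega^p=\bigotimes'_{v\nmid p\infty}\Omega_v$ fixed by $K^p\times K'^p$.
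\end{lemma}
\begin{proof}
The series $\theta(\phi)$ extends to $G\times G'\times G'$, and by Shimizu's theorem its integrals against $\pi$ span $\pi'\otimes\pi'$ (\cite{Shi}, \cite[\S2.2]{YZZ}). Since the toric period is non-zero, $B\neq0$.

The places $v\mid p\infty$ split in $E$. At such a place, use $t_2$ to integrate out the variable $u$. An invariant form on $\Omega_v\otimes\pi_v\otimes\pi_v\otimes\chi_v$ then becomes a form on $\cS(M_2(F_v))\otimes\pi_v\otimes\pi_v$ that transforms by a fixed character of $\GL_2\times\GL_2$. Such a form is unique up to a scalar, by Howe duality for this pair \cite{Howe89,Min}. This gives the factorization.

Finally, $B^p$ is a non-zero equivariant map from $\Omega^p$ to the irreducible representation $(\pi^p\otimes\pi'^p)^\vee$. So it is surjective, and it remains so on invariants.
\end{proof}

\section{The theta class}\label{s.theta}

In this section we attach to an ordinary CM datum a measure-valued class $\epsilon$ of degree $4d$ for $\Gamma^1$. The main result is Proposition \ref{prop.moments}, which expresses the moments of $\epsilon$ as complex theta series.

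\subsection{A tower of abelian schemes}
Choose an abelian variety $A_0$ over a number field with $A_0(\CC)=\CC^\Phi/\cO_\cK$. Enlarge the field so that $A_0$ has good reduction and its endomorphisms and a polarization are defined. Using $\iota$, we view $A_0$ as an abelian scheme over the ring of integers $\cO$ of a finite extension of $\Q_p$.

The field $\cK$ acts on $W$ by right multiplication, and $\langle xa,y\rangle=\langle x,y\bar a\rangle$. Call an $\cO_\cK$-lattice $\Lambda\subset W$ \emph{even} if $\langle\Lambda,\Lambda\rangle\subset2\Z$. For such a lattice put $A_\Lambda=\Lambda\otimes_{\cO_\cK}A_0$. Then $A_\Lambda(\CC)=W_\R/\Lambda$ has dimension $8d$ and Lie algebra
\[ \ft=\bigoplus_{\sigma\in\Phi_E}W\otimes_{E,\sigma}\CC,\qquad\text{where } W\otimes_\Q\CC=\ft\oplus\bar\ft. \]
The form $\frac12\langle\,,\rangle$ defines a symmetric isogeny $A_\Lambda\to A_\Lambda^\vee$. Let $\cL_\Lambda$ be the pullback of the Poincar\'e bundle along its graph. It is rigidified at the origin, and over $\CC$ it has Riemann form $\langle\,,\rangle$ and trivial semicharacter. The pair $(A_\Lambda,\cL_\Lambda)$ is functorial for $\cK$-linear isometric embeddings of even lattices. In particular $\Gamma^1$ acts on the tower.

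The Hermitian form of $\cL_\Lambda$ has signature $(4d,4d)$, since $D\oplus0$ is isotropic and $\cK$-stable. By Mumford's vanishing theorem \cite[\S16]{Mum}, applied on both fibers, $R\Gamma(A_\Lambda,\cL_\Lambda)$ is a free $\cO$-module $H_\Lambda$ placed in degree $4d$. Put $H=\varinjlim H_\Lambda$.

The colimit of the Godement complexes of the $\cL_\Lambda$ is a complex of $\Gamma^1$-modules quasi-isomorphic to $H[-4d]$. Restriction to the origin therefore gives a morphism $H[-4d]\to\cO$ in the derived category of $\cO[\Gamma^1]$-modules. As $H$ is flat and $\cO$ is complete, $\mathrm{Ext}^1_\cO(H,\cO)=0$. So this morphism is a class
\[ \epsilon\in H^{4d}(\Gamma^1,\Hom_\cO(H,\cO)). \]

\subsection{The complex fiber}\label{ss.complex}
The smooth sections of $\cL_\Lambda$ on $A_\Lambda(\CC)$ form the space $\omega_f^{\widehat\Lambda}\otimes\omega_\infty$. Evaluation at the origin is $\theta_1$, and covariant differentiation is the Heisenberg action of $W\otimes\CC$. By the characterization in \S\ref{ss.weil}, the geometric action of $\Gamma^1$ is the Weil action. So the Dolbeault complex of the tower is $\omega_f\otimes C^\bullet$, where $C^\bullet=\omega_\infty\otimes\bigwedge^\bullet\bar\ft^\vee$ is the tensor product of complexes $C_v^\bullet$ for $v\mid\infty$.

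For each such $v$ identify $F_v$ with $\CC$, and choose $e$ so that $t\mapsto t_1$ lies in $\Phi_E$. The other element of $\Phi_E$ above $v$ is then $t\mapsto\overline{t_2}$. Let $z_1,\dots,z_4$ be coordinates on $X_v$. On $\cS(X_v)$,
\[ \bar\ft\ \text{ acts by }\ \partial/\partial\bar z_i\ \text{ and }\ z_i,\qquad \ft\ \text{ acts by }\ \partial/\partial z_i\ \text{ and }\ \bar z_i. \]
Hence $C_v^\bullet[4]$ is, up to a character, the algebra of Schwartz $(0,\bullet)$-forms on $X_v$ with odd variables $\eta_1,\dots,\eta_4$ of degree $-1$ adjoined. The differential is $\bar\partial+\sum z_i\,\partial/\partial\eta_i$. The character is $\det_{X_v}\cdot|\det_{X_v}|_v^{-1/2}$. When $\nu=1$ we have $\det_{X_v}=(t_1/t_2)^{-2}$, so the product of these characters over all $v$ is $\tau^{-1}$.

The symmetric space $S_v=\HH\times\HH\times\R_{>0}$ of $\bG(F_v)$ parametrizes Hermitian metrics on $X_v=M_2(\CC)$. Explicitly, view $\HH$ as the positive Hermitian matrices of determinant one. Then $(a,b,c)$ corresponds to $\mathsf h(w,z)=c\tr(z^*bwa)$. Write $\mathsf h(w,z)=\sum\xi_iw_i$, so that the $\xi_i$ are functions on $S_v\times X_v$ that are antilinear in $z$. Let $\delta$ be the sum of the differential of $C_v^\bullet$ and the exterior derivative $d_S$ on $S_v$, and put
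\[ U_v=\exp\Big(-\delta\sum_i\xi_i\eta_i\Big)=e^{-\mathsf h(z,z)}\exp\Big(-\sum_i(d_S\xi_i+\bar\partial\xi_i)\eta_i\Big). \]
This form is $\delta$-closed, invariant, and Schwartz in $z$.

\begin{lemma}\label{lem.H}
As $\Gamma^1$-modules, $H\otimes_\cO\CC=\omega_f\otimes\tau^{-1}$. At each point of $S=\prod_vS_v$, the restriction of $U=\bigotimes_vU_v$ gives the same generator of $H^{4d}(C^\bullet)$.
\end{lemma}
\begin{proof}
By Riemann-Roch, $H_\Lambda$ has rank $[\Lambda^\vee:\Lambda]^{1/2}=\dim\omega_f^{\widehat\Lambda}$. So $H^*(C^\bullet)$ is a line in degree $4d$. Consider the functional that takes the term free of all $\eta_i$ and $d\bar z_i$ and evaluates it at $z=0$. It kills coboundaries, and it is $1$ on $U$. The character was computed above.
\end{proof}

Let $U^0$ be the component of $U$ in $C^0=\omega_\infty$. For $P\in\Sym\ft$ put $\kappa(P)=P\cdot U^0$. This is a closed $4d$-form on $S$ with values in $\omega_\infty$. If $P$ acts at $v$ as $P_1(\partial/\partial z)P_2(\bar z)$, then the factor of $\kappa(P)$ at $v$ is
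\begin{equation}\label{eq.kappa} \pm P_1(-\xi)\,P_2(\bar z)\,e^{-\mathsf h(z,z)}\,d_S\xi_1\wedge\dots\wedge d_S\xi_4. \end{equation}

\subsection{The formal group}
Since the datum is ordinary, $\cK\otimes\Q_p=\cK_\fq\times\cK_{\bar\fq}$, where $\iota\Phi$ is the set of all embeddings of $\cK_\fq$. Accordingly $W\otimes\Q_p=W_\fq\oplus W_{\bar\fq}$ is a sum of two isotropic subspaces. The $\fq$-part of $A_\Lambda[p^\infty]$ is multiplicative and the $\bar\fq$-part is \'etale.

We use the model $\omega_p=\cS(X_p)$ with $X_p=W_{\bar\fq}$, and we identify $T(F_p)$ with $F_p^\times$ by $t\mapsto t_2/t_1$. Then $\tau(t)=\Nm(t)$ for $t\in T(F)$.

Let $\Lambda$ be even, and let $\mathsf X\subset X_p$ be the lattice dual to $\Lambda_\fq$. For $n\ge0$ define even lattices $\Lambda_n\subset\Lambda_n'$ that agree with $\Lambda$ away from $p$ and at $p$ are
\[ \Lambda_\fq\oplus p^n\Lambda_{\bar\fq}\ \subset\ p^{-n}\Lambda_\fq\oplus p^n\Lambda_{\bar\fq}. \]
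We now work over $\cO_{\CC_p}$. The kernel $\mu_n$ of $A_{\Lambda_n}\to A_{\Lambda_n'}$ is diagonalizable with character group $\mathsf X/p^n\mathsf X$. It maps isomorphically onto the $p^n$-torsion of the formal group $\widehat A_\Lambda$. Thus $\widehat A_\Lambda$ is the formal torus with character group $\mathsf X$. Its ring of functions is the ring of integral measures on $\mathsf X$. This identifies $\Sym\ft$, equivariantly for $\Gamma^1$, with the polynomial functions on the $\Q_p$-vector space $X_p$. Applying an invariant differential operator $P$ and evaluating at the origin corresponds to integrating the polynomial $P$.

Since $\cL_{\Lambda_n}$ is pulled back from $A_{\Lambda_n'}$, the group $\mu_n$ acts on it. We record two consequences.

First, $H_{\Lambda_n}\otimes\cO_{\CC_p}$ is graded by $\mathsf X/p^n\mathsf X$. On the generic fiber $\mu_n=p^{-n}\Lambda_\fq/\Lambda_\fq$ acts through the Heisenberg group, so the grading decomposes a function according to its support in $\mathsf X$. Hence if $\phi\in H_\Lambda\otimes\cO_{\CC_p}$ and $f:\mathsf X\to\cO_{\CC_p}$ is locally constant, then $f\phi\in H\otimes\cO_{\CC_p}$. We apply this to a multiple of $\phi^p\otimes1_{\mathsf X}$, where $\phi^p$ lies in the prime-to-$p$ part $\omega^p$ of $\omega_f$ and $\mathsf X$ is arbitrarily large. It follows that every element of $\Hom_\cO(H,\cO)$ is a measure in the variable at $p$. So we may regard $\epsilon$ as a class
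\begin{equation}\label{eq.eps} \epsilon\in H^{4d}(\Gamma^1,\mathcal N^*),\qquad \mathcal N=\omega^p\otimes C_c(X_p,\CC_p)\otimes\tau^{-1}, \end{equation}
where $\mathcal N^*=\Hom(\omega^p,\Meas(X_p))\otimes\tau$ has the action dual to that on $\mathcal N$.

Second, the rigidification at the origin trivializes $\cL_\Lambda$ on each $\mu_n$. In the limit we obtain a trivialization $s_0$ of $\cL_\Lambda$ on $\widehat A_\Lambda$, which is functorial in $\Lambda$.

\begin{proposition}\label{prop.moments}
Let $\Delta\subset\Gamma^1$ be an arithmetic subgroup fixing $\phi\in\omega_f$. For each $j\ge 0$, the class
\[ \big(P\mapsto\epsilon(P\phi)\big)\in H^{4d}\big(\Delta,(\Sym^j\ft\otimes\tau^{-1})^\vee\big) \]
is represented by the closed form $P\mapsto\theta_1(\phi\otimes\kappa(P))$ on $\Delta\backslash S$. Here $P\phi$ is the product of $\phi$ with the polynomial $P$ on $X_p$.
\end{proposition}
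\begin{proof}
Choose a $\Delta$-stable even lattice $\Lambda$ with $\phi\in H_\Lambda\otimes\CC_p$. We compare both classes with the class $\epsilon_j$ defined, in the same way as $\epsilon$, by the equivariant map of sheaves that sends a section $s$ of $\cL_\Lambda$ to its jet $P\mapsto P(s/s_0)(0)$.

\emph{The $p$-adic comparison.} Consider the $\Delta$-equivariant map
\[ \mu_n\times A_{\Lambda_n}\xrightarrow{\ +\ }A_{\Lambda_n}\longrightarrow A_\Lambda. \]
It pulls $\cL_\Lambda$ back to $\mathrm{pr}_2^*\cL_{\Lambda_n}$, and on $H^{4d}$ it induces $\phi\mapsto\sum_{b\in\mathsf X/p^n\mathsf X}[b]\otimes1_b\phi$. Now restrict to $\mu_n\times\{0\}$. We find that the class $f\mapsto\epsilon(f\phi)$, for functions $f$ on $\mathsf X/p^n\mathsf X$, is the one defined by the map of sheaves $s\mapsto(s/s_0)|_{\mu_n}$.

Modulo any power of $p$, integral polynomials on $\mathsf X$ factor through some $\mathsf X/p^n\mathsf X$. So the moment class and $\epsilon_j$, taken with coefficients in the dual of $H_\Lambda\otimes\Sym^j\mathrm{Lie}\,A_\Lambda\otimes\cO_{\CC_p}$, agree modulo every power of $p$. The cohomology of $\Delta$ with these coefficients is finitely presented over $\cO_{\CC_p}$, hence $p$-adically separated. So the two classes are equal.

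\emph{The complex comparison.} The group $\{a\in\cK:a\bar a=1\}$ acts on the tower, and so on the formal completion of $\cL_\Lambda$ at the origin of the generic fiber. It is dense in $(S^1)^\Phi$, so it has no invariants in $\Sym^i\ft^\vee$ for $i>0$. There is therefore at most one invariant formal section with value $1$ at the origin. The section $s_0$ is invariant, and so is the constant function $1$ in the Appell-Humbert description of $\cL_\Lambda$. Hence they coincide.

In the Appell-Humbert trivialization, the $(1,0)$-part of the connection differs from $\partial$ by multiplication by antiholomorphic linear functions. These commute with holomorphic derivatives and vanish at the origin. So the jet map extends to the Dolbeault complex, as projection to degree zero followed by $s\mapsto(P\mapsto\theta_1(P\cdot s))$.

By Lemma \ref{lem.H}, multiplication by $U$ is an equivariant quasi-isomorphism from $(H_\Lambda\otimes\CC)[-4d]$ to the de Rham complex of $S$ with values in the Dolbeault complex, inducing the identity on cohomology. Its composite with the jet map is the stated form. Since $S$ is contractible, this composite represents $\epsilon_j$.
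\end{proof}

\section{The correspondence}\label{s.corr}

In this section we prove Theorem \ref{thm.C}. We turn $\epsilon$ into a kernel in \S\ref{ss.make}, and we compute its effect on classical cohomology in \S\ref{ss.classical} and \S\ref{ss.arch}.

\subsection{Construction of the kernel}\label{ss.make}
Let $\phi^p\in\Omega^p$ be fixed by $K^p\times K'^p$. Choose a compact open subgroup $K_T^pK_{T,p}\subset T(\A_f)$ on which $\chi$ is trivial and such that $K_T^p$ fixes $\phi^p$. Put $Z_T=T(\A_f)/K_T^p$ and $\mathbf K^p=K^p\times K'^p\times K_T^p$, so that
\[ Z\times Z_T=\bG(\A_f^p)/\mathbf K^p\times(G_p\times F_p^\times). \]
For $f\in C_c(G_p\times F_p^\times,\CC_p)$, use the coordinates $(y,s)$ of \S\ref{ss.weil} to define a function on $X_p\times F_p^\times$, supported where $x$ is invertible, by
\[ \phi_f(x,u)=\frac{f(y,s)}{|s|\Nm(s)}. \]
By \eqref{eq.linear}, the map $f\mapsto\phi_f$ carries the translation action of $\Gamma$ to $\rho\otimes\tau^{-1}$. We therefore have a $\Gamma^+$-equivariant map to the even part $\mathcal N_+$ of $\mathcal N$,
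\[ e_1:C_c(Z\times Z_T,\CC_p)\to\mathcal N_+,\qquad \delta_g\otimes f\mapsto(\rho(g)\phi^p\otimes\phi_f)(\cdot,1). \]

Suppose $\mathsf f$ is supported in a fixed compact set. If $e_1(\gamma\mathsf f)\neq0$, then $\nu(\gamma)$ has even valuation outside a fixed finite set of places. This leaves finitely many $\gamma\in\Gamma^+\backslash\Gamma$. Summation over $\Gamma^+\backslash\Gamma$ thus defines a $\Gamma$-equivariant map
\[ \mathrm{Coind}_{\Gamma^+}^\Gamma\,\mathcal N_+^*\longrightarrow\Meas(Z\times Z_T). \]
We have $H^*(\Gamma^1,\mathcal N^*)=H^*(\Gamma^+,\mathcal N_+^*)$. So by Shapiro's lemma, \eqref{eq.eps} gives a class
\[ \Theta(\phi^p)\in H^{4d}(\Gamma,\Meas(Z\times Z_T)). \]

It remains to integrate over $T$. The locally symmetric space of $T$ is a finite union of compact tori of dimension $d$. Its fundamental class gives an element $\vartheta\in H_d(T(F),C_c(Z_T,\CC_p))$. The continuous character $\widehat\chi(t)=\chi(t)\Nm(t_p)^k$ of $T(\A_f)$ is trivial on $T(F)$, so we may multiply $\vartheta$ by it. Define
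\[ \Xi(\phi^p)=\Theta(\phi^p)/(\widehat\chi\vartheta)\in H^{3d}(G(F)\times G'(F),\Meas(Z)) \]
by slant product, and let $J(\phi^p)$ be the associated morphism.

By construction, applying a Hecke operator away from $p$ to $\Xi(\phi^p)$ amounts to applying it to $\phi^p$. So Lemma \ref{lem.hecke} gives \eqref{eq.hecke}. By \S\ref{ss.kernels}, $J(\phi^p)$ satisfies (1) and (2) of Theorem \ref{thm.C}.

\subsection{Classical coefficients}\label{ss.classical}
Write $V=\bigotimes_{\sigma:F\to\CC}V_{n_\sigma}$, where $V_n=\Sym^n\otimes\det^{-n/2}$, and fix an invariant bilinear form on $V$. Assume that $2k-2\ge n_\sigma$ for all $\sigma$. Then for $w,w'\in V$ the function
\[ P_{w,w'}(x)=\langle w,x^{-1}w'\rangle\Nm(\det x)^{k-1} \]
is a polynomial on $X_p$. If we put $\cV=V\boxtimes V\boxtimes\tau^{-k}$, this defines a $\Gamma^1$-equivariant embedding $\cV\hookrightarrow\Sym\ft\otimes\tau^{-1}$. Its image is the tensor product over $\sigma$ of the constituents of type $V_{n_\sigma}\boxtimes V_{n_\sigma}$ in $\Sym^{2k-2}M_2(\CC)$.

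We restrict $\kappa$ to $\cV$. Its values are even functions, and evaluation at $u=1$ identifies $\Omega_\infty$ with the even part of $\omega_\infty$ at each place. So $\kappa$ becomes a $\bG(F_\infty)$-invariant form on $S$ with values in $\Omega_\infty\otimes\cV^\vee$. Finally put
\[ \phi_p=1_I(y)1_{K_{T,p}}(s)\in\Omega_p. \]

\begin{lemma}\label{lem.pairing}
Let $\alpha\in H^*_c(Y,V)$ and $\beta\in H^*(M,V)$ have degrees adding up to $3d$. Up to a sign depending only on the degrees,
\[ \langle\alpha,J(\phi^p)\beta\rangle=\int\theta(\kappa\otimes\phi_p\otimes\phi^p)\wedge\alpha\wedge\beta\cdot\chi, \]
where the integral is over the locally symmetric space of $\bG$ of level $\mathbf K=\mathbf K^p(I\times I\times K_{T,p})$.
\end{lemma}
\begin{proof}
By Poincar\'e duality, $\alpha$, $\beta$ and $\chi$ define a class
\[ \zeta\in H_{4d}\big(\Gamma,C_c(\bG(\A_f)/\mathbf K)\otimes\cV\big). \]
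By the definitions in \S\ref{ss.kernels} and \S\ref{ss.make}, the left side is the pairing of $\Theta(\phi^p)$ with the image of $\zeta$ under
\[ \delta_{(g,h,t)}\otimes w\otimes w'\mapsto\delta_{(g,h,t)^p}\otimes f,\qquad f=1_{g_pIh_p^{-1}}(y)\,1_{t_pK_{T,p}}(s)\,\langle w,yw'\rangle\Nm(s)^k. \]
For this $f$ we have $\phi_f(\cdot,1)=P_{w,w'}\cdot(\rho(g_p,h_p,t_p)\phi_p)(\cdot,1)$.

The class $\zeta$ is a finite sum of homology classes of arithmetic subgroups of $\Gamma$. As the coefficients have characteristic zero, we may shrink these subgroups so that they lie in the normal subgroup $\Gamma^+$. The pairing is then a finite sum, over these classes and over $\gamma\in\Gamma^+\backslash\Gamma$, of pairings with moment classes. Proposition \ref{prop.moments} expresses each term by means of $\theta_1$, and the sum over $\gamma$ turns $\theta_1$ into $\theta$.
\end{proof}

\subsection{The archimedean integral}\label{ss.arch}
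Fix $v\mid\infty$. The factor of $V$ at $v$ has the form $V_v=V_n\otimes\overline{V_n}$. The relative Lie algebra cohomology of $\pi_v\otimes V_v$ is one-dimensional in degrees $1$ and $2$ and vanishes otherwise. We represent its classes by closed invariant forms on $\HH$ with values in $\pi_v\otimes V_v$, and we identify invariant forms of top degree with numbers. The pairing $\langle\alpha\wedge\beta\rangle$ between degrees $1$ and $2$ is perfect.

\begin{lemma}\label{lem.arch}
If $k$ is sufficiently large in terms of $n$, there is a constant $c_v\ne0$ such that
\[ B_v(\kappa_v\wedge\alpha\wedge\beta)=c_v\langle\alpha\wedge\beta\rangle\qquad\text{whenever }\deg\alpha+\deg\beta=3. \]
\end{lemma}
\begin{proof}
Let $q_1,q_2:S_v\to\HH$ be the two projections, and let $\kappa_1$ be the value of $\kappa_v$ at the identity matrix $z=1$. This is a closed $4$-form with values in $(V_v\otimes V_v)^\vee$, invariant under the diagonal copy of $G(F_v)$. By \eqref{eq.Bv} and invariance, the left side is a fixed non-zero multiple of the fiber integral
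\[ q_{2*}\big(\kappa_1\wedge\langle q_1^*\alpha\wedge q_2^*\beta\rangle_{\pi_v}\big). \]

We claim that $q_1^*\alpha$ may be replaced by $q_2^*\alpha$. The geodesic homotopy from $q_2$ to $q_1$ gives an invariant form $\gamma$ with $d\gamma=q_1^*\alpha-q_2^*\alpha$. Consider the fiber over $b=1$, and let $\ell$ be the distance from $a$ to $1$. Since $\pi_v$ is unitary, $\gamma$ and its first derivatives are $O(e^{C\ell})$, with $C$ depending only on $n$.

On this fiber $\xi$ is the matrix $ca$, which has eigenvalues $ce^{\pm\ell}$. Each polynomial $P_1$ that occurs is $\det^{k-1-n/2}$ times a polynomial of degree $n$. So by \eqref{eq.kappa}, $\kappa_1$ and its first derivatives are bounded by a multiple of
\[ c^{2k+2}e^{(n+4)\ell}(1+ce^\ell)e^{-2c\cosh\ell}. \]
The integral of this against $dc/c$ is $O(e^{-(2k-n-2)\ell})$. For large $k$, therefore, $\kappa_1\wedge\langle\gamma\wedge q_2^*\beta\rangle$ and its first derivatives are integrable along the fibers, which are complete. By Stokes' theorem the replacement changes the fiber integral by the differential of an invariant scalar $2$-form on $\HH$. Invariant forms on a symmetric space are closed, so the claim follows.

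The fiber integral is now $q_{2*}\kappa_1$ applied to $\langle\alpha\wedge\beta\rangle_{\pi_v}$. The function $q_{2*}\kappa_1$ is closed and invariant, so it is a constant multiple of the invariant form on $V_v\otimes V_v$. It remains to see that it is non-zero.

The map $(a,c)\mapsto\xi=ca$ identifies the fiber with the cone of positive Hermitian matrices. On this cone $d\xi_1\wedge\dots\wedge d\xi_4$ is a non-zero multiple of Lebesgue measure. Take for both $P_1$ and $P_2$ the extreme weight vector $x_{11}^n(\det x)^{k-1-n/2}$. Then $P_2(1)=1$, and up to a non-zero constant the value of $q_{2*}\kappa_1$ is
\[ \int_{\xi>0}\xi_{11}^n(\det\xi)^{k-1-n/2}e^{-\tr\xi}\,d\xi>0.\qedhere \]
\end{proof}

\subsection{Proof of Theorem \ref{thm.C}}
Only (3) remains. By \cite{Har} and strong multiplicity one, the generalized eigenspace of the $T_v$ in $H^*(Y,V)$ with the eigenvalues of $\pi$ is
\[ H^*(\mathfrak g,K_\infty;\pi_\infty\otimes V)\otimes\pi_p^I\otimes(\pi^p)^{K^p}. \]
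The same holds with compact supports. For $M$ it holds with $\pi'$ in place of $\pi$, by Matsushima's formula. The map $J(\phi^p)$ respects these eigenspaces, so it is determined on them by the pairing of Lemma \ref{lem.pairing}.

The theta form has moderate growth, so in that lemma we may represent $\alpha$ by a rapidly decreasing cuspidal form \cite{Bor}. The integral is then a value of $B$. For $I$-fixed vectors, $B_p(\phi_p,f,f')$ is a fixed non-zero multiple of $\langle f,f'\rangle$. Lemmas \ref{lem.factor} and \ref{lem.arch} now give
\[ \langle\alpha,J(\phi^p)\beta\rangle=c\,\langle\alpha_\infty\wedge\beta_\infty\rangle\,\langle\alpha_p,\beta_p\rangle\,B^p(\phi^p,\alpha^p,\beta^p),\qquad c\neq0, \]
where we normalize the signs in the slant product so that the sign in Lemma \ref{lem.pairing} is $+$. The constant $c$ depends on $\phi^p$ only through the volume of $K_T^p$, and we remove this dependence by rescaling $J(\phi^p)$. By Lemma \ref{lem.factor} the last factor can be any bilinear form, so every $j$ occurs.\qed

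\section{Non-vanishing of toric periods}\label{s.nv}

In this section $F$ is a CM field with maximal totally real subfield $F^+$. To construct a CM datum that detects $\pi'$, we induce $\pi$ to $\GL_4$ over $F^+$ and descend it to a form of $\SO_5$. A Fourier coefficient of the resulting cusp form supplies both $\cK$ and $\chi$.

\subsection{Results on periods}\label{ss.cited}
We use the following four theorems. Put $\inv_v(D)=1$ if $D_v$ is split and $\inv_v(D)=-1$ otherwise.

\begin{enumerate}
\item[(a)] \emph{Toric periods} (Waldspurger, Tunnell, Saito; see \cite{Wal} and \cite[Chapter 1]{YZZ}). Let $E/F$ be quadratic with character $\eta_E$, and let $\chi$ be a character of $\A_E^\times/E^\times\A^\times$. Put $e_v=\eta_{E,v}(-1)\varepsilon(\frac12,\pi_v\times\Ind\chi_v)$. If $e_v=\inv_v(D)$ for all $v$ and $L(\frac12,\pi\times\Ind\chi)\ne0$, then $E$ embeds in $D$ and the toric period is non-zero on $\pi'$. We have $e_v=1$ if $E_v$ is split or $\pi_v$ is a principal series. We have $e_v=-1$ if $E_v$ is a field, $\pi_v$ is Steinberg and $\chi_v=1$.

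\item[(b)] \emph{The local Gross-Prasad conjecture} (\cite{MW} at finite places, \cite{Luo,CL} for tempered parameters over $\R$). Let $\varphi$ be a generic four-dimensional symplectic parameter of $F_w^+$, $\cK_w$ a quadratic \'etale algebra, and $\chi_w$ a unitary character of $\cK_w^\times/F_w^{+\times}$. Then some representation with parameter $\varphi$ of an isotropic form of $\SO_5$ has a non-zero Bessel functional of type $(\cK_w,\chi_w)$. That form is split if and only if $\varepsilon(\frac12,\varphi\otimes\Ind\chi_w)=1$.

\item[(c)] \emph{The multiplicity formula} (\cite{Art,Ish}, whose remaining inputs are supplied by \cite{AGIKMS,HD}). Let $\Pi$ be a cuspidal representation of $\GL_4$ of symplectic type, and let $\mathsf H$ be a form of $\SO_5$. An irreducible admissible adelic representation of $\mathsf H$ whose local components have the parameters of $\Pi$ occurs in the discrete spectrum. It is cuspidal, since otherwise $\Pi$ would be a non-trivial isobaric sum.

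\item[(d)] \emph{Bessel periods} (\cite{JZ}, \cite[Theorem 1.1]{FM}). If such a representation has a non-zero Bessel period of type $(\cK,\chi_0)$, with $\cK$ a field, then $L(\frac12,\Pi\times\Ind\chi_0)\neq0$.
\end{enumerate}

\subsection{Existence of CM data}\label{ss.nv}

\begin{proposition}\label{prop.nv}
Suppose $\pi$ is a twist of the Steinberg representation wherever $D$ ramifies, and let $k\ge1$. Let $\Sigma_0$ be a finite set of finite places of $F^+$ above which $D$ is split. For $w\in\Sigma_0$ fix a quadratic \'etale algebra $\cK_w$, required to be split if $\pi$ is ramified above $w$. Then $\pi'$ is detected by a CM datum of weight $k$ with $\cK^+=F^+$ and with these completions.
\end{proposition}

\begin{proof}
Twisting $\pi$ by a quadratic character of $F$ only changes $\chi$ by the composite of that character with the norm. So we are free to make such a twist, with any prescribed components at finitely many places. This preserves the property of being a principal series.

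\emph{Step 1: local data.} Let $v$ be a place where $D$ ramifies, lying over $w$. Twist so that $\pi_v$ is Steinberg. We choose a field $\cK_w$ as follows.
\begin{itemize}
\item If $w$ does not split in $F$, take any quadratic field other than $F_v$.
\item If $w$ splits as $vv'$ and $D$ ramifies at $v'$, take any quadratic field.
\item If $w$ splits as $vv'$ and $D$ is split at $v'$, consider the signs $\mu(-1)\varepsilon(\frac12,\pi_{v'}\otimes\mu)$ for the characters $\mu$ with $\mu^2=1$. There are at least four such characters, so two of them, $\mu_1\ne\mu_2$, give the same sign. Twist by $\mu_1$ at $v'$, and let $\cK_w$ correspond to $\mu_1\mu_2$.
\end{itemize}
In each case the trivial character gives the sign $\inv(D)$ in (a) at every place above $w$. We also arrange that $\pi$ is ramified at exactly one of the two places over some auxiliary split place. Then $\pi$ is not invariant under $\mathrm{Gal}(F/F^+)$.

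Let $\Sigma$ consist of $\Sigma_0$, the real places, and the places below those where $\pi$ ramifies. At the finite places of $\Sigma$ not yet treated, take $\cK_w$ split. Put $\chi_w=1$ for finite $w\in\Sigma$. For real $w$ put $\cK_w=\CC$ and $\chi_w(z)=(z/\bar z)^k$. These data give $e_v=\inv_v(D)$ for all $v$ above $\Sigma$.

\emph{Step 2: a cusp form on $\SO_5$.} The automorphic induction $\Pi$ of $\pi$ to $F^+$ is cuspidal. It is of symplectic type because $\pi$ has trivial central character. Root numbers are inductive up to Langlands' constants, which occur here to the fourth power and so equal $1$. Moreover $\prod_{v\mid w}\eta_{E,v}(-1)=1$, since $-1$ has norm $1$ from $F$ to $F^+$. Hence for $w\in\Sigma$,
\[ \varepsilon(\tfrac12,\Pi_w\times\Ind\chi_w)=\prod_{v\mid w}\inv_v(D). \]
Let $\mathsf B/F^+$ be the quaternion algebra with invariant $\prod_{v\mid w}\inv_v(D)$ at every place $w$. Let $\mathsf B^0$ be its trace zero part, and let $\mathsf H$ be the special orthogonal group of the sum of $\mathsf B^0$ and a hyperbolic plane. By (b) and (c), $\mathsf H$ has a cuspidal representation $\varsigma$ with parameter $\Pi$ such that, for each $w\in\Sigma$, $\varsigma_w$ has a non-zero Bessel functional $l_w$ of type $(\cK_w,\chi_w)$.

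\emph{Step 3: test vectors.} Let $\mathsf L\mathsf N\subset\mathsf H$ be the stabilizer of an isotropic line. Its unipotent radical $\mathsf N$ is abelian, with characters $\psi_b$ indexed by $b\in\mathsf B^0$. Over a local field, the invertible $b$ generating a given quadratic algebra form an open $\mathsf L$-orbit. The connected stabilizer $T_b$ is the unit group of that algebra modulo scalars. A Bessel functional is a continuous functional that transforms by $\psi_b$ under $\mathsf N$ and by a character under $T_b$.

Fix $w\in\Sigma$, and let $b_0$ be the element attached to $l_w$. Choose a smooth map $b\mapsto m_b\in\mathsf L(F_w^+)$ near $b_0$ with $m_bb_0=b$ and $m_{b_0}=1$. Choose a test function $a_1$ supported in its domain with $a_1(b_0)=1$. Next choose a vector $f_0\in\varsigma_w$ and $a_2\in C_c^\infty(\mathsf L(F_w^+))$ with $l_w(\varsigma_w(a_2)f_0)\ne0$. If $T_{b_0}$ is compact, we may average so that $a_2(tm)=\chi_w(t)^{-1}a_2(m)$ for $t\in T_{b_0}$.

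Let $a(n,m)$ be the inverse Fourier transform in $b$ of $a_1(b)a_2(m_b^{-1}m)$. It is Schwartz in $n$ and compactly supported in $m$, so we may put
\[ f_w=\iint a(n,m)\,\varsigma_w(nm)f_0\,dn\,dm. \]
For any continuous $(\mathsf N,\psi_b)$-equivariant functional $l$,
\[ l(f_w)=a_1(b)\int a_2(m_b^{-1}m)\,l(\varsigma_w(m)f_0)\,dm. \]
Taking $l=l_w$ shows that $f_w\neq0$. If $l(f_w)\ne0$, then $b$ generates $\cK_w$. If in addition $\cK_w$ is a field and $l$ transforms by a character of $T_b$, then that character is $\chi_w^{\pm1}$.

\emph{Step 4: a Fourier coefficient.} Let $f\in\varsigma$ be a non-zero pure tensor with components $f_w$ for $w\in\Sigma$. By weak approximation for $\mathsf H$, we have $f(g)\ne0$ for some $g$ that is trivial at the places of $\Sigma$. So some Fourier coefficient $f_b(g)$ along $\mathsf N$, with $b\in\mathsf B^0$, is non-zero. By Step 3, $\cK=F^+(b)$ has the prescribed completions. In particular $\cK$ is a CM field, and $E=F\otimes_{F^+}\cK$ is a field by Step 1.

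The function $t\mapsto f_b(tg)$ on the compact group $T_b(F^+)\backslash T_b(\A_{F^+})$ is non-zero, so it pairs non-trivially with some character. This is a non-zero Bessel period, say of type $(\cK,\chi_0)$. By Step 3 again, $\chi_{0,w}=\chi_w^{\pm1}$ at each $w\in\Sigma$ where $\cK_w$ is a field.

Put $\chi=\chi_0\circ\Nm_{E/\cK}$. The signs at the real places determine a CM type $\Phi$ with $\chi_\infty=\tau^k$. By (d),
\[ L(\tfrac12,\pi\times\Ind\chi)=L(\tfrac12,\Pi\times\Ind\chi_0)\ne0. \]
We have $e_v=\inv_v(D)$ above $\Sigma$ by Step 1, and both sides are $1$ elsewhere. So (a) shows that $(\cK,\Phi,\chi)$ detects $\pi'$.
\end{proof}

\subsection{Proofs of the main results}
Proposition \ref{prop.nv} gives no control over $\Phi$. We make $\Phi$ ordinary by changing $\iota$.

\begin{proof}[Proof of Theorem \ref{thm.A}]
Let $F_1\subset\CC$ be a Galois number field containing the images of $F$ and the eigenvalues that define $x$. The point $x$ depends only on $\iota|_{F_1}$. Choose a prime $\ell\ne p$ that splits completely in $F_1$ and above which $\pi$ and $D$ are unramified. Apply Proposition \ref{prop.nv} with $k$ large enough for Theorem \ref{thm.C}. We require $\cK$ to be split above $p$, inert at exactly one place above $\ell$, and split at the other places above $\ell$.

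Write $\cK=F^+(\sqrt\delta)$, and let $\delta_1,\dots,\delta_d\in F_1$ be the conjugates of $\delta$. For each $i$ there is a prime of $F_1$ above $\ell$ at which $\delta_i$ is the only non-square among them. So the $\delta_i$ are independent modulo squares, and $\mathrm{Aut}(\CC/F_1)$ acts transitively on the CM types of $\cK$. Some CM type is ordinary, because $\cK$ is split above $p$. After composing $\iota$ with an element of $\mathrm{Aut}(\CC/F_1)$, which does not change $x$, we may therefore assume that $\Phi$ is ordinary.

Choose a linear isomorphism
\[ \big((\pi'^p)^{K'^p}\big)^{\oplus m}\xrightarrow{\ \sim\ }\big((\pi^p)^{K^p}\big)^{\oplus m'}. \]
By Theorem \ref{thm.C}, each of its blocks is induced by a kernel. The resulting matrix of kernels satisfies the hypothesis of Lemma \ref{lem.nakayama}, and that lemma completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor.B}]
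By Theorem \ref{thm.A}, $z$ is a point of $\cE_Y$. In characteristic zero, pullback of cohomology from $\PGL_2$ to $\GL_2$ is injective, so $z$ gives a point of an eigenvariety for $\GL_2/F$. Johansson and Newton \cite{JN}, building on \cite{Sch}, construct a continuous two-dimensional Galois determinant on the reduced eigenvariety whose Frobenius traces are the $T_v$ for almost all $v$. Its specialization at $z$ comes from a semisimple representation, which is the one required.
\end{proof}

\end{document}
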